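\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Associated varieties and continuous spectra of unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\Herm}{\mathcal{H}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\V}{\operatorname{V}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
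\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\numberwithin{equation}{section}
\begin{document}
\begin{abstract}
We prove that the restriction of an irreducible unitary representation of a real reductive group to an arbitrary reductive subgroup has Lebesgue spectrum along affine subspaces whose directions are determined by the associated variety. Kobayashi's conjecture on discrete decomposability follows. The method also applies to $L^2$ of any real algebraic variety with a reductive group action, and shows that its discrete series have rational infinitesimal characters.
\end{abstract}
\maketitle

\section{Introduction}
Let $\bG$ be a connected reductive algebraic group over $\R$, and $G$ a connected finite cover of $\bG(\R)^\circ$. Take a connected reductive $\R$-subgroup $\bH\subset\bG$ and let $H\subset G$ be the corresponding connected Lie subgroup. Gothic letters denote complexified Lie algebras. Choose a Cartan involution $\theta$ of $G$ preserving $H$. It gives maximal compact subgroups $K\supset K_H$ and decompositions $\g=\kf\oplus\pf$, $\h=\kf_H\oplus\pf_H$. We identify $\g$ with $\g^*$ by the trace form $(\cdot,\cdot)$ of a faithful real representation in which $\theta$ is the negative transpose.

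Let $\pi$ be an irreducible unitary representation of $G$ and $M$ its Harish-Chandra module. Its {\it associated variety} $\V(M)\subset\pf$ is the support of $\gr M$ for any good filtration. This is a closed $K$-stable cone of nilpotent elements. The orbit method suggests that $\pi|_H$ should be governed by the projection $\pr:\g^*\rightarrow\h^*$. A first instance can be read off from Losev's canonical filtration \cite{Lo}. For semisimple $G$, the annihilator of the corresponding module $\gr M$ is radical. So an element of $\h$ that vanishes on $\V(M)$ preserves the filtration and acts locally finitely. We show that this is part of a general rule: $\V(M)$ determines the directions of the continuous spectrum of $\pi|_H$.

To formulate the rule, choose a $\theta$-stable maximal $\R$-torus $\bT\subset\bH$ with Weyl group $W$. Put $E:=X^*(\bT)\otimes\R$. Real and imaginary parts in $\tf^*$ are taken with respect to $\tf^*=E\oplus iE$. The center of $U(\h)$ is $\Zc=\C[\tf^*]^W$. A vector $v$ in a unitary representation of $H$ defines a finite positive measure on the unitary dual of $H$. Push it to $\tf^*/W$ by the infinitesimal character, and let $\mu_v$ be the $W$-invariant lift of the result to $\tf^*$.

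\begin{defi}
A finite positive measure on $\tf^*$ is {\it elementary} if it is $f$ times the Lebesgue measure on $\lambda+iE'$. Here $\lambda\in\tf^*$, $E'\subset E$ is a rational subspace, and $f$ is a nonzero meromorphic function on $\lambda+E'_\C$. For $E'=0$ this is a point mass.
\end{defi}

Let $\V_H(M)\subset\tf^*$ be the set of common zeroes of those $p\in\C[\h^*]^{\bH}=\C[\tf^*]^W$ that vanish on $\pr\V(M)$. So $\V_H(M)/W$ is the closure of the image of $\V(M)$ in $\h^*/\!/\bH$.

\begin{Thm}\label{Thm:main}
For every nonzero $v\in M$ the following hold.
\begin{enumerate}
\item The measure $\mu_v$ is a finite sum of elementary measures.
\item If these are carried by $\lambda_j+iE_j$, $j=1,\ldots,n$, then $\bigcup_jE_{j,\C}=\V_H(M)$.
\end{enumerate}
\end{Thm}

Thus $\pi|_H$ has no singular continuous spectrum, and complementary series parameters never vary continuously in it. The largest number of continuous parameters is $\dim\V_H(M)$. Corollary \ref{Cor:integral} restates this as a direct integral decomposition. The theorem does not compute the points $\lambda_j$ or the multiplicities.

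\begin{Ex}
Let $H=\operatorname{SL}_2(\R)$ be embedded diagonally in $G=H\times H$, and let $\pi=\pi_1\boxtimes\pi_2$ with infinite dimensional factors. In weight coordinates $e_i,f_i$, the variety $\V(M_i)$ is $\{e_if_i=0\}$ or one of its two lines. The symbol of the Casimir element of $\h$ restricts to a multiple of $e_1f_2+e_2f_1$. So $\V_H(M)=\{0\}$ when both factors are holomorphic or both are antiholomorphic, and $\V_H(M)=\tf^*$ otherwise. In the second case $\pi_1\otimes\pi_2$ contains principal series with Lebesgue measure. This agrees with the known decompositions \cite{Re}.
\end{Ex}

The case $\V_H(M)=\{0\}$ answers a question of Kobayashi. He conjectured in \cite{Ko3} that, for symmetric pairs, discreteness of the Hilbert space decomposition forces discreteness of the algebraic one, and that the multiplicities are then finite. For $\xi\in\pf$, let $\xi_H\in\pf_H$ denote its orthogonal projection.

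\begin{Thm}\label{Thm:discrete}
The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\pi|_H$ is a Hilbert direct sum of irreducible representations.
\item[(b)] $M$ is a direct sum of irreducible $(\h,K_H)$-modules.
\item[(c)] $\pr\V(M)$ consists of nilpotent elements.
\item[(d)] $(\xi_H,\xi_H)=0$ for all $\xi\in\V(M)$.
\item[(e)] $M$ has finite multiplicities for $K':=K_H\cdot Z_K(\pf_H)^\circ$.
\end{itemize}
If $(\g,\h)$ is a symmetric pair, then $K'$ can be replaced with $K_H$ in (e), and so the multiplicities in (a) are finite.
\end{Thm}

The proof of Theorem \ref{Thm:main}(1) uses little about $\pi$. It also gives the following result, in which $L^2$ means square integrable half-densities.

\begin{Thm}\label{Thm:varieties}
Let $X$ be a smooth quasi-projective $\bH$-variety over $\R$. The spectral measure of $\Zc$ on $L^2(X(\R))$ is equivalent to a countable sum of Lebesgue measures on subspaces $\lambda_j+iE_j$, where the points $\lambda_j\in E$ and the subspaces $E_j\subset E$ are rational. In particular, for every $x\in X(\R)$, each irreducible subrepresentation of $L^2(Hx)$ has a rational infinitesimal character.
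\end{Thm}

The algebraic theory of discrete decomposability is due to Kobayashi \cite{Ko1,Ko2}, who proved (b)$\Rightarrow$(c) and found the criterion for admissibility under compact subgroups. Kitagawa \cite{Ki} showed that algebraic $\Zc$-supports are unions of affine subspaces and studied their relation to nilpotent orbits. The purely algebraic implications in Theorem \ref{Thm:discrete} overlap with these works. The new point there is that (a) implies the other conditions; see \cite{DGV} for earlier results on discrete series. For general restrictions and homogeneous spaces, \cite{HHO,HO} study the support of the spectral measure at infinity, rather than its measure class. For real spherical spaces, a Plancherel theory is developed in \cite{DKKS}, and the integrality properties of discrete series are established in \cite{KKOS}. Theorem \ref{Thm:varieties} needs no sphericity.

In Section \ref{S_spectral} we show that the Laplace transform of $\mu_v$ satisfies a holonomic system on $\bT$. Section \ref{S_measures} is the core of the paper: it classifies positive measures with this property. Its use of positivity is in the spirit of Langlands' analysis of the residual spectrum \cite{La}. The three theorems are deduced in Section \ref{S_proofs}.

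\section{Spectral measures}\label{S_spectral}
\subsection{Estimates}
The trace form is a rational inner product on $E$. We use it to identify $E$ with $X_*(\bT)\otimes\R$, and extend it bilinearly to $\tf^*$. Let $\tilde W$ be the finite group of isometries of $E$ generated by $W$ and $\theta$, and put
$$\Herm:=\{\nu\in\tf^*\mid\bar\nu\in\tilde W\nu\}.$$
If $\bar\nu=w\nu$, then $w$ fixes $\re\nu$ and negates $\im\nu$. Hence
\begin{equation}\label{eq:orth}
(\im\nu,y)=0\text{ for all }y\in E\text{ fixed by }w,\text{ including }y=\re\nu.
\end{equation}
We call a finite measure $\mu$ on $\tf^*$ {\it tame} if $\re\nu$ is bounded on its support and $e^{\epsilon|\nu|}$ is integrable for some $\epsilon>0$.

We will use the reduction to real infinitesimal character, \cite[Theorem 16.10]{Kn}; it is stated there for linear groups, and the proof applies to finite covers. Every irreducible unitary representation of $H$ has the form
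\begin{equation}\label{eq:induced}
\tau=\Ind_P^H(\sigma\otimes e^{i\eta}).
\end{equation}
Here $P=LAN$ is the Langlands decomposition of a parabolic subgroup, $\sigma$ is an irreducible unitary representation of $L$ with real infinitesimal character, and $\eta\in\operatorname{Lie}(A)^*$. Up to conjugacy, the infinitesimal character $\nu$ of $\tau$ has $\im\nu=\eta$, and $\re\nu$ is the infinitesimal character of $\sigma$.

For a smooth vector $v$ and $z\in\Zc$ we have
\begin{equation}\label{eq:moments}
\langle zv,v\rangle=\int z\,d\mu_v,\qquad\|zv\|^2=\int|z|^2d\mu_v.
\end{equation}

\begin{Lem}\label{Lem:tame}
Let $v$ be an analytic $K_H$-finite vector in a unitary representation of $H$. Then $\mu_v$ is tame and supported on $\Herm$.
\end{Lem}
\begin{proof}
The Hermitian dual of a module with infinitesimal character $\nu$ has infinitesimal character $\theta\bar\nu$. So $\mu_v$ is supported on $\Herm$.

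Suppose that $\tau$ in (\ref{eq:induced}) contains a $K_H$-type $\delta$. Then $\sigma$ contains a constituent of $\delta|_{K_H\cap L}$. The noncompact part of the Casimir element of $L$ is nonpositive on $\sigma$. Hence $|\re\nu|^2\leqslant|\rho|^2+c(\delta)$, where $c(\delta)$ is the Casimir eigenvalue of $\delta$. Since $v$ involves finitely many $\delta$, the real part is bounded on the support of $\mu_v$.

On $\Herm$, the Casimir element $\Omega\in\Zc$ equals $|\re\nu|^2-|\im\nu|^2-|\rho|^2$. Analyticity gives $\|\Omega^nv\|\leqslant C^{n+1}(2n)!$. By (\ref{eq:moments}), $\int|\nu|^{2n}d\mu_v\leqslant C_1^{n+1}(2n)!$ for some $C_1$, which gives the exponential moment.
\end{proof}

\subsection{Holonomic functions}\label{SS_holonomic}
A germ of a holomorphic function on a smooth affine variety $Y$ is called {\it (regular) holonomic} if it generates a (regular) holonomic module over the algebra $D(Y)$ of algebraic differential operators. Algebraic functions and their complex powers are regular holonomic. Both classes are closed under sums, products, differential operators and pullbacks by morphisms. Indeed, the new germ generates a subquotient of the module obtained by the corresponding operation on $D$-modules, and these operations preserve (regular) holonomicity \cite{HTT}.

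The same holds for integration over a compact real variety. Let $Y$ be defined over $\R$, with $Y(\R)$ compact. Let $f(y,z)$ be a real analytic density on $Y(\R)$ that depends holomorphically on $z$ near a point $z_0$ of another smooth affine variety. Suppose that its germs along $Y(\R)\times\{z_0\}$ are (regular) holonomic. Since $Y(\R)$ has finitely many components, $f$ generates a (regular) holonomic module $N$. By the Stokes formula, integration over $Y(\R)$ factors through the coinvariants of vector fields on $Y$ in $N$. This is the top direct image of $N$. So $\int_{Y(\R)}f(y,z)$ is (regular) holonomic.

For an analytic vector $v$, we write $\varphi_v$ for the holomorphic germ at $1$ of the matrix coefficient $g\mapsto\langle gv,v\rangle$. The next lemma is known, compare to \cite{Gi2,Li}.

\begin{Lem}\label{Lem:coefficient}
For $v\in M$, the germ $\varphi_v$ on $\bG$ is regular holonomic.
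\end{Lem}
\begin{proof}
Vectors in $M$ are analytic. By Casselman's theorem, $M$ embeds into a minimal principal series, and the $K$-finite functional $\langle\cdot,v\rangle$ extends to it. Hence
$$\varphi_v(g)=\int_Ka(kg)^{\lambda}\,\bigl\langle F(\kappa(kg)),F'(k)\bigr\rangle\,dk,$$
where $a,\kappa$ are the Iwasawa projections, $\lambda$ is a complex parameter, and $F,F'$ are $K$-finite vector valued functions on $K$. The Iwasawa projections are algebraic. So the integrand is built from algebraic functions and their complex powers.
\end{proof}

\subsection{The Laplace transform}\label{SS_Laplace}
For a tame measure $\mu$, put
$$\Lap_\mu(x):=\int e^{(\nu,x)}d\mu(\nu),\qquad x\in E.$$
This function is real analytic. We view $E$ inside $\bT(\C)$ via the exponential map. Then $D:=D(\bT)=\bigoplus_me^mS$ acts on functions on $E$. Here $m$ runs over $X^*(\bT)$, and $p\in S:=\C[\tf^*]$ acts as the constant coefficient operator $p(\partial)$. We write $\partial_y\in S$ for the linear form $\nu\mapsto(\nu,y)$. We have
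\begin{equation}\label{eq:growth}
p(\partial)\Lap_\mu=\Lap_{p\mu},\qquad|\Lap_{p\mu}(x)|\leqslant C_pe^{r|x|},
\end{equation}
where $r$ bounds $|\re\nu|$ on the support of $\mu$. It is important that $r$ does not depend on $p$. We say that a tame measure $\mu$ is {\it holonomic} if $D\Lap_\mu$ is a holonomic module.

Let $H^u$ be a compact real form of $\bH(\C)$. For $v$ as in Lemma \ref{Lem:tame}, define a conjugation invariant germ at $1\in\bH$ by
$$\Phi_v(g):=\int_{H^u}\varphi_v(ugu^{-1})\,du.$$
Let $\Delta:=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})$ and $d(\nu):=\prod_{\alpha>0}(\nu,\alpha)/(\rho,\alpha)$.

\begin{Prop}\label{Prop:transform}
Near $0$ we have $|W|\,\Lap_{\mu_v}=d(\partial)(\Delta\,\Phi_v|_{\bT})$. In particular, if $\varphi_v$ is (regular) holonomic on $\bH$, then $\Lap_{\mu_v}$ is (regular) holonomic.
\end{Prop}
\begin{proof}
For $x\in\tf$, put $z_n(x):=\int_{H^u}\operatorname{Ad}(u)x^n\,du\in\Zc$. The Taylor series of $\Phi_v(e^x)$ is $\sum_n\langle z_n(x)v,v\rangle/n!$. We claim that, as formal series in $x$,
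$$d(\partial)\Bigl(\Delta(x)\sum_n\frac{z_n(x)(\nu)}{n!}\Bigr)=\sum_{w\in W}e^{(w\nu,x)}.$$
Let $\nu$ be the infinitesimal character of a finite dimensional irreducible representation of $\bH$. Then the sum over $n$ is its character divided by its dimension, and the claim follows from Weyl's formulas. Such $\nu$ are Zariski dense, and each Taylor coefficient is polynomial in $\nu$. So the claim holds for all $\nu$. Integrate it against $\mu_v$ and use (\ref{eq:moments}). The last assertion follows from Section \ref{SS_holonomic}.
\end{proof}

\section{Holonomic measures}\label{S_measures}
In this section $\bT$ is any torus, $E$ carries a rational inner product, and $\tilde W$ is any finite group of isometries of $E$.

\begin{Thm}\label{Thm:measures}
A positive holonomic measure supported on $\Herm$ is a finite sum of elementary measures.
\end{Thm}

We first treat measures with constant real part, and then show that only finitely many real parts occur.

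\subsection{Initial ideals}
For $y\in E$ and $P=\sum_me^mp_m\in D$, let $\ini_yP$ be the sum of the nonzero terms for which $(m,y)$ is maximal. For a left ideal $I$, let $\ini_yI$ be the left ideal spanned by the initial forms of its elements. We need two facts.
\begin{itemize}
\item[(I1)] If $D/I$ is holonomic, then so is $D/\ini_yI$, \cite[Theorem 2.2.1]{SST}.
\item[(I2)] The space $E$ is partitioned into finitely many relatively open convex rational polyhedral cones, on each of which $\ini_yI$ is constant, \cite{ACG}, \cite[Chapter 2]{SST}.
\end{itemize}
These are stated for the Weyl algebra and the weights $(y,-y)$. They pass to $D$ by inverting the coordinates.

\begin{Lem}\label{Lem:face}
Let $\mu$ be holonomic and $I$ be the annihilator of $\Lap_\mu$. Let $y\in E$ and $c\in\C$ be such that $\re(\nu,y)\leqslant\re c$ on the support of $\mu$. Let $\mu'$ be the restriction of $\mu$ to $\{(\nu,y)=c\}$. Then $\ini_yI$ annihilates $\Lap_{\mu'}$. So $\mu'$ is holonomic.
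\end{Lem}
\begin{proof}
For $p\in S$ and fixed $x$, the function $s\mapsto e^{-cs}\Lap_{p\mu}(x+sy)$ is bounded on $[0,\infty)$. By dominated convergence, its mean over $[0,R]$ tends to $\Lap_{p\mu'}(x)$ as $R\rightarrow\infty$. Take $P=\sum e^mp_m\in I$ and let $k$ be the maximum of $(m,y)$. Then
$$0=\sum_me^{((m,y)-k)s}\,e^{(m,x)}\,e^{-cs}\Lap_{p_m\mu}(x+sy).$$
The terms with $(m,y)<k$ tend to zero. Taking means gives $(\ini_yP)\Lap_{\mu'}=0$. Now use (I1).
\end{proof}

\begin{Lem}\label{Lem:b}
Let $\mu$ be holonomic, $I$ the annihilator of $\Lap_\mu$, and $C\neq\{0\}$ one of the cones in (I2). For every $y'$ in the span of $C$ there is a nonzero polynomial $b_{C,y'}\in\C[s]$ with the following property. Given $y\in C$ and $R>0$, one can find
\begin{itemize}
\item a finite product $b$ of polynomials $b_{C,y'}(s-(m,y'))$ with $m\in X^*(\bT)$,
\item and an open cone in $E$ containing $y$,
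\end{itemize}
such that $q(\partial)b(\partial_{y'})\Lap_\mu(x)=O(e^{-R|x|})$ on this cone, for every $q\in S$.
\end{Lem}
\begin{proof}
Let $J$ be the common initial ideal on $C$. It is stable under $[\partial_y,\cdot]$ for all $y\in C$, and hence under $[\partial_{y'},\cdot]$. So right multiplication by $\partial_{y'}$ is an endomorphism of $D/J$. By (I1), the endomorphism algebra of $D/J$ is finite dimensional. Let $b_0=b_{C,y'}$ be the minimal polynomial of this endomorphism.

The element $b_0(\partial_{y'})\in J$ is homogeneous of degree $0$. Hence it equals $\ini_yP$ for some $P\in I$. So, for some $\delta>0$, there is a finite relation
\begin{equation}\label{eq:relation}
b_0(\partial_{y'})\Lap_\mu=\sum_{(m,y)\leqslant-\delta}e^mp_m(\partial)\Lap_\mu.
\end{equation}
Note that $b_0(\partial_{y'}-(m,y'))\,e^m=e^m\,b_0(\partial_{y'})$. Apply to (\ref{eq:relation}) the product of the operators $b_0(\partial_{y'}-(m,y'))$ over all $m$ that occur, and substitute (\ref{eq:relation}) in every term on the right. We get a relation of the same shape with $2\delta$ in place of $\delta$.

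Repeating this, we find $b$ such that $b(\partial_{y'})\Lap_\mu$ is a finite sum of terms $e^mp(\partial)\Lap_\mu$ with $(m,y)<-(R+r)|y|$. These finitely many inequalities persist on an open cone around $y$. Applying $q(\partial)$ does not enlarge the set of $m$. The estimate now follows from (\ref{eq:growth}).
\end{proof}

If $y'$ is a cocharacter, the roots of $b$ differ from roots of $b_{C,y'}$ by integers. Note also that the span of $C$ has a basis of cocharacters lying in $C$.

\subsection{Constant real part}
\begin{Prop}\label{Prop:constant}
A positive holonomic measure $\mu$ supported on $\lambda+iE$ is a finite sum of elementary measures.
\end{Prop}
\begin{proof}
We use induction on $\dim E$, the case $E=0$ being trivial. Multiplication by $e^{-\lambda}$ preserves holonomicity, so assume that $\lambda=0$.

Fix $R>0$. For each $y\neq0$, apply Lemma \ref{Lem:b} with a cocharacter $y'$ in the cone $C$ containing $y$. Finitely many of the resulting open cones cover the unit sphere. Let $p$ be the product of the corresponding polynomials $b(\partial_{y'})$. It is a product of factors $(\nu,y')-c$ with nonzero cocharacters $y'$, and
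$$\Lap_{p\mu}(x)=O(e^{-R|x|})\quad\text{on all of }E.$$
The left hand side is the Fourier transform of $p\mu$. Hence $p\mu$ has a density that extends holomorphically to $\{|\re\nu|<R\}$. Dividing by $p$, we see that, away from $\{p=0\}$, the measure $\mu$ has a density that is meromorphic in this tube. The absolutely continuous part of $\mu$ does not depend on $R$. So it is zero or elementary.

The rest of $\mu$ lies on finitely many hyperplanes $\{(\nu,y')=c\}$ with $c\in i\R$. The restriction $\mu'$ of $\mu$ to such a hyperplane is holonomic by Lemma \ref{Lem:face}. After translating $\mu'$, its Laplace transform is constant along the subtorus defined by $y'$. Restricting it to a complementary subtorus, we see that $\mu'$ is a holonomic measure for a smaller torus. By induction, it is a finite sum of elementary measures.

Finally, a hyperplane either carries a given elementary measure or is a null set for it. So, on discarding repetitions, these restrictions add up to the rest of $\mu$.
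\end{proof}

\subsection{Proof of Theorem \ref{Thm:measures}}\label{SS_real_parts}
\begin{proof}
For a tame measure $\mu'$, let $\Sigma(\mu')\subset E$ be the closure of the set of real parts of points in its support. This set is compact.

In Steps 1 and 2 we take $q\in S$ nonnegative on $\Herm$ and put $\mu':=q\mu$. We assume that $\xi\neq0$ is a point of maximal norm in $\Sigma(\mu')$. Let $C$ be the cone from (I2), for the measure $\mu$, that contains $\xi$.

{\it Step 1}. We claim that $\mu'(\{\re\nu=\xi\})>0$. For $0<\delta<|\xi|^2$, put
$$A:=\{\nu\in\operatorname{supp}\mu'\mid\re(\nu,\xi)>|\xi|^2-\delta\}.$$
Since $|\re\nu|\leqslant|\xi|$, we have $|\re\nu-\xi|^2<2\delta$ on $A$. Choose $\delta$ so small that an element of $\tilde W$ fixing a point of this ball also fixes $\xi$. By (\ref{eq:orth}), the number $(\nu,\xi)$ is then real for $\nu\in A$.

Apply Lemma \ref{Lem:b} with $y=y'=\xi$. Let $b^*$ be the polynomial whose coefficients are conjugate to those of $b$. We get
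$$\int(bb^*)((\nu,\xi))\,e^{s(\nu,\xi)}d\mu'(\nu)=O(1)\qquad(s\rightarrow+\infty).$$
The integral over the complement of $A$ is $O(e^{(|\xi|^2-\delta)s})$. Hence
$$\int_A|b((\nu,\xi))|^2\,e^{s((\nu,\xi)-|\xi|^2+\delta)}d\mu'(\nu)=O(1).$$
The exponent is positive on $A$. By monotone convergence, $b((\nu,\xi))=0$ almost everywhere on $A$. So $(\nu,\xi)$ takes only finitely many values there.

On the other hand, $\xi\in\Sigma(\mu')$, so the set $\{\re(\nu,\xi)>|\xi|^2-\epsilon\}$ has positive measure for every $\epsilon>0$. Therefore the value $|\xi|^2$ is taken on a set of positive measure. On the support of $\mu'$, the conditions
\begin{equation}\label{eq:top}
\re(\nu,\xi)=|\xi|^2,\qquad\re\nu=\xi,\qquad(\nu,\xi)=|\xi|^2
\end{equation}
are equivalent, by the maximality of $|\xi|$ and (\ref{eq:orth}). The claim follows.

{\it Step 2}. We claim that $\xi$ lies in a closed discrete set that depends on $\mu$ but not on $q$. Let $\mu'_\xi\neq0$ be the restriction of $\mu'$ to $\{\re\nu=\xi\}$. Fix a basis of the span of $C$ consisting of cocharacters in $C$. For $y'$ in this basis, let $b$ be given by Lemma \ref{Lem:b} with $y=\xi$. By (\ref{eq:top}) and dominated convergence,
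$$b(\partial_{y'})\Lap_{\mu'_\xi}(x)=\lim_{s\rightarrow+\infty}e^{-s|\xi|^2}\,b(\partial_{y'})q(\partial)\Lap_\mu(x+s\xi)=0.$$
By the uniqueness of the Fourier transform, $b((\nu,y'))=0$ on the support of $\mu'_\xi$. Hence
\begin{equation}\label{eq:exponents}
(\xi,y')\in\{\re c\mid b_{C,y'}(c)=0\}+\Z.
\end{equation}
The vector $\xi$ lies in the span of $C$, so it is determined by the numbers $(\xi,y')$. There are finitely many cones $C$, and the claim follows.

{\it Step 3}. Now we remove the real parts in order of decreasing norm. Put
$$q_\xi(\nu):=\prod_{w\in\tilde W}\bigl((\nu,w\xi)-|\xi|^2\bigr)^2.$$
This is the square of a $\tilde W$-invariant polynomial with real coefficients. So it is nonnegative on $\Herm$. As in (\ref{eq:top}), at a point $\nu\in\Herm$ with $|\re\nu|\leqslant|\xi|$ it vanishes exactly when $\re\nu\in\tilde W\xi$.

Let $\mu_0:=\mu$. As long as $\Sigma(\mu_k)\not\subset\{0\}$, choose $\xi_k\in\Sigma(\mu_k)$ of maximal norm and put $\mu_{k+1}:=q_{\xi_k}\mu_k$. By induction, $\mu_k$ is equivalent to the restriction of $\mu$ to the set where $\re\nu\notin\bigcup_{j<k}\tilde W\xi_j$. By Step 1, the points $\xi_k$ are distinct. They are bounded, so by Step 2 the process stops at some $\mu_n$, which is supported on $iE$.

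Every $\mu_k$ is a polynomial multiple of $\mu$, and so is holonomic. For $k<n$ and $\xi\in\tilde W\xi_k$, the restriction of $\mu_k$ to $\{\re\nu=\xi\}$ is holonomic by Lemma \ref{Lem:face} and (\ref{eq:top}). By Proposition \ref{Prop:constant}, these restrictions and $\mu_n$ are finite sums of elementary measures. We recover the corresponding parts of $\mu$ on dividing by $\prod_{j<k}q_{\xi_j}$, which is nonzero almost everywhere on them. This keeps the densities meromorphic, and the parts exhaust $\mu$.
\end{proof}

\section{Restrictions and associated varieties}\label{S_proofs}
\subsection{Proof of Theorem \ref{Thm:main}}
The proof of (2) compares two characteristic varieties. Regular singularities play the role that the radical annihilator played in the introduction. The argument is modeled on the characterization of character sheaves by nilpotent singular support \cite{Gi2,MV}.

\begin{proof}
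By Lemma \ref{Lem:coefficient}, the restriction of $\varphi_v$ to $\bH$ is regular holonomic. So (1) follows from Lemma \ref{Lem:tame}, Proposition \ref{Prop:transform} and Theorem \ref{Thm:measures}.

Both sides of (2) are closed $W$-stable cones. So we must show that a homogeneous invariant polynomial $p$ of positive degree vanishes on all $E_j$ if and only if it vanishes on $\pr\V(M)$.

Suppose first that $p$ vanishes on all $E_j$. The element $z:=\prod_{j,w}p(\nu-w\lambda_j)$ of $\Zc$ vanishes on the support of $\mu_v$. So $zv=0$ by (\ref{eq:moments}). The filtration $U(\g)_{\leqslant k}v$ of $M$ is good and $\gr M$ is cyclic. Hence the symbol of $z$, a power of $p\circ\pr$, vanishes on $\V(M)$.

For the rest of the proof assume that $p$ vanishes on $\pr\V(M)$.

{\it Step 1}. Let $Y$ be a smooth $\bH$-variety with moment map $\mathsf{m}:T^*Y\rightarrow\h^*$. Call a regular holonomic $D_Y$-module $N$ {\it null} if $p\circ\mathsf{m}$ vanishes on $\Ch N$. Null modules form a Serre subcategory. By Kashiwara's estimate \cite{Ka1}, proper equivariant direct images of null modules have null cohomology.

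Let $j$ be the inclusion of the complement of a divisor that is locally defined by a function $f$ annihilated by $\h$. We claim that $j_*$ takes null modules to null modules. Indeed, by \cite[Theorem 3.2]{Gi1}, $\Ch(j_*N)$ is the limit of $\Ch N+s\,d\log f$ as $s\rightarrow0$. Since $\mathsf{m}(d\log f)=0$, all these sets lie in the closed set $\{p\circ\mathsf{m}=0\}$.

{\it Step 2}. Let $\bH$ act on $\bG$ and on itself by right translations. The annihilator of $v$ in $U(\g)$, acting by left invariant operators, kills $\varphi_v$. So $N:=D(\bG)\varphi_v$ is null.

The quotient $\bG/\bH$ is affine. Hence $\bH\subset\bG$ is the zero set of finitely many right invariant functions. The local cohomology of $N$ along $\bH$ is computed by the \v{C}ech complex of these functions, so it is null by Step 1. By Kashiwara's equivalence, the pullback $N'$ of $N$ to $\bH$ is null as well.

Pull $N'$ back along the smooth map $\bH\times\bH\rightarrow\bH$, $(u,g)\mapsto ugu^{-1}$. The result is null for right translations of $g$, because its moment map differs from that of $N'$ by $\operatorname{Ad}(u)$. Choose a smooth compactification of the first factor whose boundary is a divisor. Step 1 then shows that the direct images to the second factor are null. By Section \ref{SS_holonomic}, $D(\bH)\Phi_v$ is null.

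{\it Step 3}. It follows that $\Phi_v$ is annihilated by an operator $P\in D(\bH)$ whose symbol is a power $(p\circ\mathsf{m})^k$. Both $\Phi_v$ and the symbol are conjugation invariant. So, by averaging, we can take $P$ invariant. Harish-Chandra's radial part homomorphism (see \cite{Gi3}) gives $\operatorname{rad}P\in D(\bT)$ with symbol $p^k$ such that
$$(\operatorname{rad}P)(\Delta\Phi_v|_\bT)=\Delta\,(P\Phi_v)|_\bT=0.$$
By Proposition \ref{Prop:transform}, $D\Lap_{\mu_v}$ is regular holonomic, and $p$ vanishes on its characteristic variety in $T^*\bT=\bT\times\tf^*$.

{\it Step 4}. It is enough to prove $p|_{E_j}=0$ when $\lambda_j+E_{j,\C}$ is maximal among our affine subspaces. Choose $q\in S$ that vanishes on the other subspaces but not on this one. Then
$$q(\partial)\Lap_{\mu_v}=e^{\lambda_j}\Lap',$$
where $\Lap'$ is a function on the quotient torus $\bT'$ with $X^*(\bT')\otimes\R=E_j$. It is the Fourier transform of a density that is nonzero almost everywhere. So no nonzero element of $S':=\C[E_{j,\C}]$ annihilates $\Lap'$. By Step 3, the module $N_0:=D(\bT')\Lap'$ is regular holonomic, and $p|_{E_{j,\C}}$ vanishes on $\Ch N_0$.

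Assume that $p|_{E_j}\neq0$. Then the graph of a generic invariant $1$-form on $\bT'$ misses $\Ch N_0$. By \cite{FK}, the de Rham Euler characteristic of $N_0$ is the intersection number of this graph with the characteristic cycle, so it is zero. By \cite{LS}, up to sign it also equals the dimension of $\operatorname{Frac}(S')\otimes_{S'}N_0$. So $N_0$ is a torsion $S'$-module, a contradiction.
\end{proof}

\begin{Cor}\label{Cor:integral}
There is a decomposition into a countable sum
$$\pi|_H\cong\bigoplus_j\int_{B_j}^{\oplus}m_j(\eta)\Ind_{P_j}^H(\sigma_j\otimes e^{i\eta})\,d\eta.$$
Here $(P_j,\sigma_j)$ are as in (\ref{eq:induced}), $B_j\subset\operatorname{Lie}(A_j)^*$ is an affine subspace with rational direction, $d\eta$ is its Lebesgue measure, and $m_j:B_j\rightarrow\{0,1,\ldots,\infty\}$ is measurable. The maximum of $\dim B_j$ over the nonzero summands is $\dim\V_H(M)$.
\end{Cor}
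\begin{proof}
The space $M$ is dense and has countable dimension. So the spectral measure of $\Zc$ is equivalent to a countable sum of elementary measures. In particular, outside a null set only countably many real parts occur. An infinitesimal character is shared by finitely many irreducible representations, so only countably many pairs $(P,\sigma)$ are relevant.

Split the unitary dual accordingly, and choose the parameter $\eta$ measurably on each part. The map from $\eta$ to the infinitesimal character is an affine embedding followed by the quotient by $W$. So the spectral measure in $\eta$ is absolutely continuous with respect to the sum of the Lebesgue measures on those $\lambda_j+iE_j$ that lie in the image of the embedding. This gives the decomposition. The last claim is Theorem \ref{Thm:main}(2).
\end{proof}

\subsection{A question of Kobayashi}
We start with a geometric lemma. A bar now denotes conjugation with respect to the real form $\operatorname{Lie}G$. The Hermitian form $-(x,\theta\bar x')$ on $\g$ is positive definite.

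\begin{Lem}\label{Lem:nullcone}
Suppose that (d) of Theorem \ref{Thm:discrete} holds. Then $\{0\}$ is the only closed $K'_\C$-orbit in $\V(M)$. For a symmetric pair, the same is true for $K_{H,\C}$.
\end{Lem}
\begin{proof}
The variety $\V(M)$ is $K_\C$-stable. Differentiating $(\xi_H,\xi_H)=0$ along $\kf$ gives $([\xi,\xi_H],\kf)=0$. As $[\xi,\xi_H]\in\kf$, we get
\begin{equation}\label{eq:commute}
[\xi_H,\xi]=0\quad\text{for all }\xi\in\V(M).
\end{equation}

Let $\xi$ be a vector of minimal norm in a closed $K'_\C$-orbit. Then $[\xi,\bar\xi]$ is orthogonal to $\kf'$, and in particular to $\kf_H$. Put $\cf:=\{x\in\pf_H\mid[x,\xi]=0\}$. For $x\in\pf_H$ we have $[x,\bar x]\in\kf_H$, and hence
$$\|[\bar x,\xi]\|^2-\|[x,\xi]\|^2=([x,\bar x],[\xi,\bar\xi])=0.$$
So $\cf$ is stable under conjugation. It is therefore spanned by real, hence semisimple, elements, and the form is nondegenerate on it. A semisimple element is orthogonal to every nilpotent element commuting with it, so $(\cf,\xi)=0$. By (\ref{eq:commute}), $\bar\xi_H\in\cf$. Thus $\|\xi_H\|^2=(\bar\xi_H,\xi)=0$.

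Now differentiate (\ref{eq:commute}) at this $\xi$ along $\kf$. Since $\xi_H=0$, we get $[\kf,\xi]_H\subset\cf$. But $[\kf,\xi]_H$ is the orthogonal complement of $\cf$ in $\pf_H$. Nondegeneracy forces $\cf=\pf_H$.

So $\xi$ and $\bar\xi$ centralize $\pf_H$, and $[\xi,\bar\xi]\in\kf'$. Being orthogonal to $\kf'$, this bracket is zero. Then $\xi$ is both semisimple and nilpotent, and so $\xi=0$.

For a symmetric pair, take $\xi$ minimal in a closed $K_{H,\C}$-orbit. The same argument gives $\xi_H=0$. Then $\xi,\bar\xi\in\h^\perp$, so $[\xi,\bar\xi]\in\kf_H$, and again $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:discrete}]
Consider the condition
\begin{itemize}
\item[(*)] $\Zc$ acts locally finitely on $M$.
\end{itemize}
By (\ref{eq:moments}), it means that $\mu_v$ has finite support for every $v\in M$.

The fibers of the infinitesimal character map are finite. So (a) holds if and only if all $\mu_v$ are atomic. By Theorem \ref{Thm:main}(1), an atomic $\mu_v$ has finite support. Hence (a)$\Leftrightarrow$(*). By Theorem \ref{Thm:main}(2), (*) is equivalent to $\V_H(M)=\{0\}$, that is, to (c).

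Clearly (b) implies (*). Conversely, under (*), every finitely generated $(\h,K_H)$-submodule of $M$ has finite length. It is unitary, hence semisimple. This gives (b).

The implication (c)$\Rightarrow$(d) is obvious. Assume (d), and choose a $K$-stable good filtration of $M$. By Lemma \ref{Lem:nullcone}, the $K'$-invariants in $S(\g)/\operatorname{Ann}\gr M$ form a finite dimensional algebra. Each $K'$-isotypic component of $\gr M$ is finitely generated over this algebra. This gives (e). For a symmetric pair it gives (e) for $K_H$.

Finally, assume (e), or its version for $K_H$. Write $\h=\h_n\oplus\h_c$ as a sum of ideals, where $\h_n=\pf_H+[\pf_H,\pf_H]$ and $\h_c\subset\kf$. The center of $U(\h_n)$ commutes with $K'$, so it preserves the finite dimensional isotypic components. The center of $U(\h_c)$ acts locally finitely too. So (*) holds.
\end{proof}

\subsection{Algebraic varieties}
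It remains to prove Theorem \ref{Thm:varieties}. The extra ingredient is the quasi-unipotence of local monodromy.

Let $\mathcal G$ be the class of holonomic modules all of whose simple constituents occur in $D$-modules underlying rational mixed Hodge modules. It contains the modules generated by algebraic functions. By \cite{Sa}, it is stable under tensor products, inverse and direct images, and nearby cycles, and the monodromy on nearby cycles is quasi-unipotent. We need the following consequence.
\begin{itemize}
\item[(I3)] Suppose that $D/I\in\mathcal G$ and $y$ is a nonzero cocharacter. Then $D/\ini_yI\in\mathcal G$, and the minimal polynomial of right multiplication by $\partial_y$ on it has rational roots.
\end{itemize}
Indeed, we can assume that $y$ is primitive and write $\bT=\C^\times\times\bT'$ accordingly. Then $D/\ini_yI$ is the associated graded module of a good $V$-filtration of $D/I$ at one end of $\C^\times$. By \cite{Ka2}, its constituents are external products of $t^\alpha$ with constituents of the nearby cycles. The exponents $\alpha$, and the roots in question, are modulo $\Z$ and up to sign the logarithms of the monodromy eigenvalues divided by $2\pi i$. So they are rational.

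\begin{proof}[Proof of Theorem \ref{Thm:varieties}]
By equivariant completion and resolution of singularities, $X$ is a dense open subset of a smooth projective $\bH$-variety over $\R$. The added real points have measure zero. So we can assume that $X$ is projective.

Embed $X$ equivariantly into $\mathbb P^N$ over $\R$, so that $K_H$ acts orthogonally on $\R^{N+1}$. Let $\omega$ be the induced Riemannian density on $X(\R)$. Consider the half-densities
$$v=P(x)\,|x|^{-\deg P}\,\omega^{1/2},$$
where $P$ is a homogeneous polynomial of even degree. They are $K_H$-finite analytic vectors. By the Stone--Weierstrass theorem they are dense in $L^2(X(\R))$.

The compact set $X(\R)$ lies in the affine variety $X\setminus\{\sum x_i^2=0\}$, and $\varphi_v(g)$ is the integral over $X(\R)$ of a density that is algebraic in $(g,x)$. By Section \ref{SS_holonomic} and Proposition \ref{Prop:transform}, $D\Lap_{\mu_v}\in\mathcal G$. By Lemma \ref{Lem:tame} and Theorem \ref{Thm:measures}, $\mu_v$ is a finite sum of elementary measures.

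To see that their base points can be taken rational, we go through Section \ref{S_measures} again. By (I3), $b_{C,y'}$ has rational roots for every cocharacter $y'\in C$. So (\ref{eq:exponents}) shows that every real part $\xi$ occurring in $\mu_v$ is rational.

The measures to which Proposition \ref{Prop:constant} is applied arise from $\mu_v$ by polynomial multiplication, by Lemma \ref{Lem:face} in a rational direction, and by translation by $-\xi$. By (I3), their Laplace transforms generate modules in $\mathcal G$. Hence, in the proof of that proposition, each hyperplane $\{(\nu,y')=c\}$ has $c$ rational. It meets $iE$ only if $c=0$. The inductive step also stays within $\mathcal G$. So all subspaces have the form $\xi+iE'$ with $\xi$ and $E'$ rational.

Summing over a countable dense set of vectors $v$ gives the first assertion. For the second, $Hx$ is open in the real points of the smooth variety $\bH x$. So $L^2(Hx)$ is a summand of a representation of the kind just considered. An irreducible subrepresentation gives an atom of the spectral measure, and atoms occur only at the points $\lambda_j$ with $E_j=0$.
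\end{proof}

\end{document}
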